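# Counterexamples to Matui's AH conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every countable group is the quotient of the topological full group of some minimal principal ample groupoid by its alternating subgroup. The first homology of the groupoid can independently be any countable free abelian group. This disproves Matui's AH conjecture and answers a question of Nekrashevych. The conjecture also fails for free minimal actions of the free group $\mathbb F_2$ on the Cantor set. The proof lifts the multiresolution method of Ara and Exel from monoids to fundamental groupoids.

## 1. Introduction

Let $G$ be a minimal effective ample groupoid with Cantor unit space. Write $\mathsf F(G)$ for its topological full group and $\mathsf D(G)$ for the commutator subgroup. A *transposition* exchanges two disjoint clopen sets by a compact open bisection and its inverse, and fixes everything else. The transpositions generate a normal subgroup $\mathsf S(G)$. The analogous 3-cycles generate the alternating group $\mathsf A(G)$.

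Matui's **AH conjecture** [M16, Conjecture 2.9] asserts that there is an exact sequence
$$H_0(G)\otimes\mathbb Z/2\longrightarrow \mathsf F(G)_{\rm ab}\xrightarrow{\ I\ }H_1(G)\longrightarrow 0,$$
where $I$ is the index map. Nekrashevych [N] proved that $\mathsf A(G)$ is simple and lies in every nontrivial normal subgroup of $\mathsf F(G)$. He asked for a minimal example with $\mathsf A(G)\ne\mathsf D(G)$, and noted that $\mathsf S(G)=\ker I$ in all examples known to him.

**Previous results.** Matui proved the conjecture for principal almost finite groupoids and for products of shifts of finite type [M12, M15, M16]. He also proved that $\mathsf D(G)$ is simple when $G$ is almost finite or purely infinite [M15]. Nyland and Ortega [NO] proved the conjecture for graph groupoids.

The strongest general result is due to Li [L, Corollary 6.14]: the conjecture holds whenever $G$ has comparison. Comparison is now known for actions of amenable groups [GL], for principal amenable minimal groupoids [ET], and for all amenable or fiberwise supramenable minimal ample groupoids [LMW].

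Boldrini and Prasad [BP] constructed topologically free minimal actions of $\mathbb F_\infty$ without comparison. Failure of comparison does not by itself decide the conjecture. To my knowledge, both the conjecture and Nekrashevych's question have remained open.

**Theorem A.** *Let $Q$ be a countable group and let $r\in\{0,1,\dots,\aleph_0\}$. There is a second countable, Hausdorff, principal, minimal ample groupoid $G$, with Cantor unit space and an invariant probability measure, such that $\mathsf S(G)=\mathsf A(G)$ and*
$$\mathsf F(G)/\mathsf A(G)\cong Q,\qquad H_0(G)\otimes\mathbb Z/2=0,\qquad H_1(G)\cong\mathbb Z^{(r)},\qquad I=0 .$$

Here $\mathsf F(G)_{\rm ab}\cong Q_{\rm ab}$ and $\mathsf D(G)/\mathsf A(G)\cong[Q,Q]$. Three cases stand out.

- For $Q=1$ and $r=1$, the group $\mathsf F(G)$ is simple, but $H_1(G)=\mathbb Z$.
- For $Q=\mathbb Z/3$ and $r=0$, both outer terms of the AH sequence vanish, but the middle term does not.
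- For nonabelian $Q$, we have $\mathsf A(G)\neq\mathsf D(G)$, and $\mathsf D(G)$ is not simple.

So exactness can fail at either position, whatever maps are used.

**Theorem B.**

1. *For every finitely presented group $Q$ there is a free minimal action of $\mathbb F_2$ on the Cantor set, with an invariant probability measure, whose groupoid $H$ has the following properties: $H_0(H)\otimes\mathbb Z/2=0$, the group $H_1(H)$ is torsion-free, and $Q$ is a retract of $\mathsf F(H)/\mathsf A(H)$.*
2. *There is a free minimal action of $\mathbb F_5$ on the Cantor set whose index map is not surjective.*

Take $Q=\mathrm{Sym}(3)$ in (1). Then $\mathsf F(H)_{\rm ab}$ has torsion, so the conjecture fails, and $\mathsf D(H)$ is not perfect. By Li's theorem this action lacks comparison. Thus comparison can fail for *free* minimal actions of *finitely generated* groups.

**Method.** Ara and Exel [AE] turn a monoid presentation into a dynamical system by repeatedly replacing each relation with its generic refinement, the *multiresolution*. Each step is a unitary embedding of monoids. Since unitary embeddings are stable under pushout [W], the original monoid survives in the type semigroup.

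The type semigroup records whether two sets are equidecomposable, while the full group records the ways in which they are. We therefore replace the monoid by the fundamental groupoid of its presentation and prove the corresponding pushout lemma. We then add two further refinements, which force freeness and minimality.

The groupoid we use is a commutative version of the diagram groupoids of [GS] and a reversible version of the Petri net categories of [MM]. The category of bisections in Section 5 follows [L]. The refinement arguments are related in spirit to round elimination [B] and to Marks's games [Ma].

## 2. Nets and unitary functors

A *net* $N=(M,T)$ consists of a commutative monoid $M$ of *markings* and a set $T$ of *transitions* $t\colon t^-\to t^+$, with $t^\pm\in M$. Every net carries a *weight*: an additive map $\mu\colon M\to[0,\infty)$ with $\mu(t^-)=\mu(t^+)$ for all $t$.

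Define a square complex $\Sigma(N)$ with vertex set $M$ as follows.

- For $t\in T$ and $m\in M$ there is an edge $(t,m)\colon m+t^-\to m+t^+$. Traversing it is called *firing* $t$, forwards or backwards, in the *context* $m$.
- For each pair $s\neq t$ and each $m\in M$ there is a square. It identifies the two paths from $m+s^-+t^-$ to $m+s^++t^+$ obtained by firing $s$ and $t$ in either order.

Let $\Pi(N)$ be the fundamental groupoid on the vertex set, and let $\pi(N,u)$ be its group at $u$. Each arrow has a *firing vector* in $\mathbb Z^{(T)}$, which counts firings with signs.

Translation by a marking $n$ gives a functor $\alpha\mapsto\alpha+n$. For arrows $\alpha\colon a\to a'$ and $\beta\colon b\to b'$,
$$(\alpha+b')(\beta+a)=(\beta+a')(\alpha+b).\tag{1}$$
For edges this is a square or a tautology, and the general case follows by induction. Write $\alpha+\beta$ for the common value. This sum is associative, commutative and compatible with composition. Taking $\beta=\alpha^{-1}$ gives
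$$\alpha+\alpha^{-1}=\mathrm{id}.\tag{2}$$

A functor $\varphi\colon\Pi(N)\to\Pi(N')$ is *additive* if it is a weight-preserving monoid homomorphism on objects and $\varphi(\alpha+n)=\varphi(\alpha)+\varphi(n)$. An additive functor is *unitary* if it is fully faithful and satisfies:

**(U)** If $m'+\varphi(n)$ is connected to $\varphi(m)$ and $\mu(m)\le1$, then $m'$ is connected to some $\varphi(m_1)$.

**Lemma 1 (pushout).** *Let $\varphi\colon\Pi(M,T_0)\to\Pi(M',T_0')$ be unitary. Let $T_1$ be a further set of weight-preserving transitions on $M$, regarded also as transitions $\varphi(s^-)\to\varphi(s^+)$ on $M'$. Then*
$$\tilde\varphi\colon\Pi(M,T_0\sqcup T_1)\to\Pi(M',T_0'\sqcup T_1),\qquad (s,m)\mapsto(s,\varphi (m))\quad(s\in T_1),$$
*is fully faithful on the markings of weight at most $1$.*

*Proof.* By (1), $\tilde\varphi$ is a well-defined additive functor extending $\varphi$.

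A *chart* of $m'\in M'$ is a pair $(m,\eta)$, where $\mu(m)\le1$ and $\eta\colon\varphi(m)\to m'$ is an arrow of $\Pi(M',T_0')$. Call $m'$ *good* if it has a chart. Two charts of $m'$ are related by a unique arrow $\gamma\colon m_1\to m_2$ of $\Pi(M,T_0)$ with $\varphi(\gamma)=\eta_2^{-1}\eta_1$. These changes of chart compose transitively. A chart $(m,\eta)$ of $m'$ induces the chart $(m+n,\eta+\varphi(n))$ of $m'+\varphi(n)$, provided $\mu(m+n)\le1$.

Let $s\in T_1$. If one end of the edge $(s,m')$ is good, then $m'$ is good by (U), and hence so is the other end. So the good markings form a union of components.

Given charts at its two ends, each edge between good markings can be read as an arrow of $\Pi(M,T_0\sqcup T_1)$:

- Read a $T_0'$-edge $\alpha$ as $\varphi^{-1}(\eta_2^{-1}\alpha\eta_1)$.
- For $s\in T_1$, choose a chart $(m,\eta)$ of $m'$. Read $(s,m')$ as $(s,m)$ in the induced charts, and compose with changes of chart for any other charts.

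The second reading does not depend on $(m,\eta)$, because (1) gives $(s,m_2)(\gamma+s^-)=(\gamma+s^+)(s,m_1)$.

We check that the readings respect squares. This may be done in any charts. For two transitions of $T_0'$ it is clear.

For the square formed by $s\in T_1$ and a $T_0'$-edge $\alpha\colon m_1'\to m_2'$, choose charts $(m,\eta)$ of $m_1'$ and $(m,\alpha\eta)$ of $m_2'$. In the induced charts both $s$-edges read $(s,m)$, and the other two edges read as identities.

For a square formed by $s,s'\in T_1$ in context $m'$, property (U) gives a chart $(m,\eta)$ of $m'$. In the induced charts we read the square formed by $s,s'$ in context $m$.

Fixing one chart for each good marking therefore defines a functor $\rho$ on the good components. The arrows $\eta$ give a natural isomorphism $\tilde\varphi\rho\cong\mathrm{id}$, by (1). In the charts $(m,\mathrm{id})$, the image of any edge reads as that edge, so $\rho\tilde\varphi\cong\mathrm{id}$. ∎

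## 3. Three refinements

A *Petri net* $(P,T)$ is a net with $M=\mathbb N^{(P)}$, where the set $P$ of *places* and the set $T$ are countable. We require $t^\pm\ne0$ for all $t$, and $\mu(p)>0$ for all $p$. Define $\partial\colon\mathbb Z^{(T)}\to\mathbb Z^{(P)}$ by $\partial t=t^+-t^-$.

The net is *ordinary* if every $t^\pm$ is a set, that is, has coefficients at most $1$. An ordinary net $(P,T_0)$ is a *marked graph* if the sets $t^-$ are pairwise disjoint and the sets $t^+$ are pairwise disjoint.

In a marked graph, a place $p$ is an output of at most one transition ${}^\bullet p$ and an input of at most one transition $p^\bullet$. Write $*$ for a missing one, and put $x(*)=0$. Then
$$(\partial x)(p)=x({}^\bullet p)-x(p^\bullet).$$
Let $\Delta$ be the directed graph with vertex set $T_0$ and an edge $p\colon{}^\bullet p\to p^\bullet$ whenever both ends exist. A transition is *$m$-frozen* if it lies on a directed cycle of $\Delta$ on which $m$ vanishes.

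The reachability part of the next lemma is essentially classical [CHEP].

**Lemma 2.** *In a marked graph, firing vectors identify the arrows $m\to n$ with the vectors $x\in\mathbb Z^{(T_0)}$ that satisfy $m+\partial x=n$ and vanish on the $m$-frozen transitions.*

*Proof.* Firing preserves the sum of a marking around each directed cycle. So frozen transitions stay frozen and never fire.

Conversely, let $x\neq0$ be as stated. By symmetry assume $\max x>0$, and let $W$ be the finite set where the maximum is attained. If $t\in W$ has an input $p$ with $m(p)=0$, then $x({}^\bullet p)\ge x(t)$, so ${}^\bullet p\in W$. If every $t\in W$ had such an input, $W$ would contain a frozen cycle. Hence some $t\in W$ can fire forwards. Fire it and use induction on $\sum|x(t)|$.

For uniqueness, consider two consecutive firings in opposite directions. If they use the same transition, they cancel. Otherwise disjointness of inputs, or of outputs, gives a square that interchanges them. In a nonempty loop with firing vector zero, some transition fires in both directions. Moving forward firings past backward ones makes these two firings adjacent, unless a cancellation occurs earlier. By induction on length, the loop is trivial. ∎

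A *refinement* of $(P,T_0)$ is a marked graph $(P',T_0')$ with a finite-to-one surjection $P'\to P$ and, for each $t\in T_0$, a finite set of *children* in $T_0'$. We require the following.

- Different transitions have disjoint sets of children. Transitions with no parent are allowed.
- The inputs of the children of $t$ partition the preimage of $t^-$, and likewise for outputs.
- The weights of the places over $p$ add up to $\mu(p)$.

Let $\varphi$ send a place to the sum of the places over it, and a transition to the sum of its children. Both maps are injective, and $\partial\varphi=\varphi\partial$. Sending $(t,m)$ to $\varphi(m)+\sum_{t'}(t',0)$, summed over the children of $t$, makes $\varphi$ an additive functor.

By Lemma 2, $\varphi$ is unitary provided the following hold.

**(R1)** If $\partial x'=\varphi(f)$ with $f\in\mathbb Z^{(P)}$, then $x'=\varphi(x)$ for some $x$.

**(R2)** A vector $x$ vanishes on the $m$-frozen transitions if and only if $\varphi(x)$ vanishes on the $\varphi(m)$-frozen transitions.

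**(R3)** Let $f=m-n$ for markings $m,n$ with $\mu(m)\le1$. If $m'=\varphi(f)+\partial x'\ge0$, then $m'$ is connected to some $\varphi(m_1)$.

If neither marked graph has directed cycles, then (R2) is vacuous, and for (R3) it suffices to find $x$ with $f+\partial x\ge0$.

We verify these conditions for three refinements. In each, $T_0$ is finite, and places that are not involved stay unchanged.

### Resolution

Suppose $\Delta$ has no directed cycles. A *route* is a sequence $\gamma=(p_0,t_1,p_1,\dots,t_k,p_k)$ with
$$p_{i-1}\in t_i^-,\qquad p_i\in t_i^+,\qquad {}^\bullet p_0=p_k^\bullet=*.$$
Replace the marked graph by the disjoint union of its routes, with transitions
$$(\gamma,t_i)\colon(\gamma,p_{i-1})\to(\gamma,p_i).$$
Give each place of $\gamma$ the weight $\prod_{i=0}^k\mu(p_i)\big/\prod_{i=1}^k\mu(t_i^+)$. Summing over the routes through $p$ gives $\mu(p)$. For a single transition, this is the multiresolution of [AE] at one relation.

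*(R1).* The number $x'(\gamma,t_i)$ equals both $-\sum_{j<i}f(p_j)$ and $\sum_{j\ge i}f(p_j)$. Any initial segment ending at $t$ can be joined to any final segment starting at $t$. So $x'(\gamma,t)$ depends only on $t$.

*(R3).* The sum of $f$ along each route is nonnegative. Let $x(t)$ be the least sum of $f$ along an initial segment of a route ending at $t$. If $p^\bullet\neq*$, then $x(p^\bullet)\le x({}^\bullet p)+f(p)$. If $p^\bullet=*$, then $x({}^\bullet p)+f(p)$ is a sum along a whole route. Hence $f+\partial x\ge0$.

### Twisting

Let $K$ be a finite primitive directed graph: any two vertices are joined by walks of every sufficiently large length. Choose positive edge weights $\nu$ of total mass $1$, with equal inflow and outflow at each vertex.

Replace each place $p$ that meets $T_0$ by places $(p,e)$ of weight $\mu(p)\nu(e)$, one for each edge $e$ of $K$. Give $t$ one child $(t,v)$ for each vertex $v$ of $K$, with
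$$(t,v)^-=t^-\times\{\text{edges into }v\},\qquad (t,v)^+=t^+\times\{\text{edges out of }v\}.$$
Put $x'(*,v)=0$. By primitivity, the preimage $C\times K$ of a directed cycle $C$ of $\Delta$ is strongly connected. Also, directed cycles upstairs project to closed walks. These two facts give (R2).

*(R1).* For every edge $v\to w$ we have $x'({}^\bullet p,v)-x'(p^\bullet,w)=f(p)$. Fix $t$ and vertices $v_0,w_0$. Choose walks $(v_i)$ and $(w_i)$ of the same length from these vertices to a common endpoint. Follow outputs from $t=t_0$ to $t_1,t_2,\dots$ for that many steps, or until $*$ is reached. The difference $x'(t_i,v_i)-x'(t_i,w_i)$ is independent of $i$ and vanishes at the end. So $x'(t,v_0)=x'(t,w_0)$.

*(R3).* Put $x(t)=\min_v x'(t,v)$ and $m_1=f+\partial x$. Given $p$, choose $v$ with $x'({}^\bullet p,v)=x({}^\bullet p)$, and an edge $e\colon v\to w$. Then
$$m_1(p)\ge f(p)+x'({}^\bullet p,v)-x'(p^\bullet,w)=m'(p,e)\ge0.$$
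Now $m'=\varphi(m_1)+\partial y$, where $y=x'-\varphi(x)$ has minimum $0$ on the children of each transition.

Suppose $m_1$ vanishes on a directed cycle $C$. Since $m'\ge0$, the function $y$ is nonincreasing along the edges of $C\times K$. It is therefore constant there, hence zero. By Lemma 2, $m'$ is connected to $\varphi(m_1)$.

### Stacking

A *column* is a sequence of distinct places $p_0,\dots,p_k$, with $k\ge0$, together with transitions $p_{i-1}\to p_i$. Let $C_1,\dots,C_h$ be disjoint columns, and let $T_0$ consist of their transitions. Write $\mu_i$ for the common weight of the places of $C_i$. Choose an integer $L>1/\min_i\mu_i$ so large that
$$\nu_j=\frac1{2L}\Big(\mu_j-\frac{\sum_i\mu_i}{L+h}\Big)>0\quad\text{for all }j.$$

Form a column $C_j'$ by concatenating $2L+2$ copies of $C_j$ and two copies of every other $C_i$. Consecutive copies are joined by new transitions with no parent. Give the places of $C_j'$ weight $\nu_j$. This is a refinement, because $2L\nu_i+2\sum_j\nu_j=\mu_i$.

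Let $f_i$ be the sum of $f$ over $C_i$. The sum of $\varphi(f)$ over $C_j'$ is
$$2Lf_j+2\sum_i f_i.\tag{3}$$

*(R1).* All the numbers (3) vanish, so all $f_i$ vanish. Also $f$ vanishes outside the columns. Hence $f=\partial x$ for some $x$. Since $\partial$ is injective on disjoint columns, $x'=\varphi(x)$.

*(R3).* The numbers (3) are nonnegative, and $\sum_i f_i\le1/\min_i\mu_i<L$. So every integer $f_j$ is nonnegative. Redistributing $f$ within each column gives $x$ with $f+\partial x\geq0$.

### Refining part of a net

Let $N=(P,T)$ be ordinary, and refine a marked graph $T_0\subseteq T$ in one of these three ways. Give every other transition $s$ the single child $\varphi(s^-)\to\varphi(s^+)$. The result is an ordinary net $N'$. We may also reverse some transitions beforehand and reverse their children afterwards.

**Proposition 3.** *The functor $\Pi(N)\to\Pi(N')$ is fully faithful on markings of weight at most $1$, and $\varphi$ induces an isomorphism between the kernels of $\partial$.*

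*Proof.* The first claim is Lemma 1. For the second, suppose $\partial(x'+\varphi(y))=0$, with $x'$ supported on $T_0'$ and $y$ on $T\setminus T_0$. Then $\partial x'=\varphi(-\partial y)$, so $x'=\varphi(x)$ by (R1). Since $\varphi$ is injective, $\partial(x+y)=0$. ∎

## 4. The limit groupoid

This section and the next prove the following realization theorem.

**Theorem 4.** *Let $N=(P,T)$ be a Petri net with $\sup_t t^\pm(p)<\infty$ for each $p$, and let $u\ne0$ be a marking. There is a second countable, Hausdorff, principal, minimal ample groupoid $G$, with Cantor unit space and an invariant probability measure, such that $\mathsf S(G)=\mathsf A(G)$ and*
$$\mathsf F(G)/\mathsf A(G)\cong\pi(N,u),\qquad H_0(G)\otimes\mathbb Z/2=0,\qquad H_1(G)\cong\ker\partial .$$
*Under these isomorphisms, the index map sends a loop to its firing vector.*

**The initial net.** Scale the weight so that $\mu(u)=1$. Replace each place $p$ by a finite column of places of weight $\mu(p)$. Take its height to be at least $u(p)$ and at least every $t^\pm(p)$. Lift $u$ and each $t^\pm$ to sets with the prescribed number of places in each column. This gives an ordinary net $N^0$ and a marking $u^0$.

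By Lemma 2, collapsing the columns is a fully faithful functor from the groupoid of the column net to $\Pi(P,\emptyset)$. It is surjective on objects, hence unitary. Lemma 1 gives $\pi(N^0,u^0)\cong\pi(N,u)$. Forgetting the coordinates of the column transitions identifies the kernels of $\partial$, compatibly with firing vectors.

**The sequence.** We build successive refinements $N^k=(P^k,T^k)$. A *root* is a transition of $N^0$, or one created without a parent. The initial column transitions, the roots created by stacking, and all their descendants are called *vertical*. At every stage the vertical transitions will form a marked graph without directed cycles.

There are three kinds of task.

- **(a)** For each $k$ and each $t\in T^k$ with $t^-\cap t^+=\emptyset$: at some later stage, resolve the set of all current descendants of $t$.
- **(b)** For each $k$, each set of $\ell\ge1$ transitions in $T^k$, and each choice of reversals making this set a marked graph: at some later stage, twist the set of its descendants, with the same reversals. Use as $K$ two directed cycles of lengths $\ell+1$ and $\ell+2$ sharing one vertex.
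- **(c)** For $j=1,2,\dots$ in order: take all places over the first $j$ initial columns, or all places if $P$ is finite. Resolve the vertical transitions on them. These places now form finitely many columns. Stack those columns.

Each stage creates countably many tasks, so we can arrange that every task is performed.

**The space.** Let $X=\varprojlim P^k$. It is a countable disjoint union of compact, metrizable, zero-dimensional spaces. The weights define a Radon measure $\mu$ on $X$.

Write $X(A)$ for the compact open set determined by a finite set $A$ of places, and put $U=X(u^0)$. The groupoid $\Pi=\varinjlim\Pi(N^k)$ has object set $C_c(X,\mathbb N)$. By Proposition 3,
$$\Pi(1_U,1_U)\cong\pi(N,u).\tag{4}$$

**The maps.** Fix $t\in T^k$. After task (b) for $\{t\}$, each descendant of $t$ has disjoint input and output, because $K$ has no loops. The tasks (a) then give the following shrinking property: for every $j$, each sufficiently late descendant of $t$ has all its inputs over one place of $P^j$, and likewise its outputs.

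Let $E_t$ be the inverse limit of the finite sets of descendants of $t$. The natural maps $X(t^\pm)\to E_t$ are continuous. They are surjective by compactness and injective by the shrinking property. So they define a homeomorphism
$$\theta_t\colon X(t^-)\to X(t^+).$$
Descendants of $t$ give restrictions of $\theta_t$. Every clopen subset of $X(t^-)$ is a finite disjoint union of sets $X(t'^-)$ with $t'$ a descendant of $t$. In particular, $\theta_t$ preserves $\mu$.

Call a countable family $(\theta_i)$ of homeomorphisms between compact open subsets of $X$ a *treeing* if the multigraph with edges $\xi\to\theta_i\xi$ is a forest. Its groupoid is the topological disjoint union of the graphs of the maps $\theta_w$, over all reduced words $w$. This groupoid is second countable, Hausdorff, principal and ample.

**Lemma 5.** *The maps $\theta_t$, for $t$ a root, form a treeing.*

*Proof.* Suppose there is a cycle of length $\ell\geq1$, with distinct vertices $\xi_1,\dots,\xi_\ell$ and distinct edges. By the shrinking property, at a late stage these edges belong to $\ell$ distinct transitions. When oriented along the cycle, these transitions have pairwise disjoint inputs and pairwise disjoint outputs. They therefore give a task (b).

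Just after that task, the edge from $\xi_i$ to $\xi_{i+1}$ belongs to a transition $(t_i,v_i)$. The place $(p,e)$ of $\xi_{i+1}$ is an output of $(t_i,v_i)$ and an input of $(t_{i+1},v_{i+1})$. So $e$ goes from $v_i$ to $v_{i+1}$. This gives a closed walk of length $\ell$ in $K$, and there is none. ∎

Let $\widetilde G$ be the groupoid of this treeing, let $R$ be the subgroupoid generated by the vertical maps, and put $G=\widetilde G|_U$.

Let $V\subseteq X$ be nonempty, compact and open, and let $\xi\in X$. After a sufficiently late stacking, $\xi$ lies in a new column and $V$ is a union of places of the new columns. Each new column contains a positive even number of these places. This has two consequences.

- Every $R$-orbit is dense.
- Every compact open set is the disjoint union of two clopen sets exchanged by a compact open bisection of $R$.

Hence $U$ is a Cantor set, $G$ is minimal, and $\mu|_U$ is an invariant probability measure. Every generator $[1_V]$ of $H_0(G)$ is divisible by $2$, so $H_0(G)\otimes\mathbb Z/2=0$.

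Halving also shows that every transposition is a double transposition of four equivalent clopen sets, and so a product of two 3-cycles. Thus $\mathsf S(G)=\mathsf A(G)$.

## 5. The full group and homology

**Lemma 6.** *Let $(\theta_i)$ be a treeing on $X$. Suppose that arrows $c(\theta_i|_V)\colon1_V\to1_{\theta_iV}$ of $\Pi$ are given for all clopen $V\subseteq\operatorname{dom}\theta_i$, additively in $V$. Then $c$ extends uniquely to all compact open bisections, preserving identities and composition and taking disjoint unions to sums. It takes transpositions to identities.*

*Proof.* Put $c(\theta_i^{-1}|_{\theta_iV})=c(\theta_i|_V)^{-1}$, and define $c(\theta_w|_V)$ by composition. The result is additive in $V$ and unchanged by free reduction of $w$.

Because the graph is a forest, a compact open bisection is uniquely a finite disjoint union of nonempty restrictions $\theta_w|_{V_w}$ with distinct reduced words $w$. Define its value to be the sum of their values. Multiplicativity follows by subdividing domains. The last claim follows from (2). ∎

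For a root $t$, define $c(\theta_t|_V)=\sum(t',0)$, summed over descendants $t'$ at a common stage whose sets $X(t'^-)$ partition $V$. This is well defined in $\Pi$ and additive in $V$. So Lemma 6 applies to $\widetilde G$.

**Proposition 7.** *The map $c$ induces an isomorphism $\mathsf F(G)/\mathsf S(G)\cong\Pi(1_U,1_U)$.*

*Proof.* For $m\in C_c(X,\mathbb N)$ put $X_m=\{(\xi,i):1\le i\le m(\xi)\}$. Let $\mathcal B$ be the groupoid of homeomorphisms $X_m\to X_n$ that are locally of the form $(\xi,i)\mapsto(\theta_w\xi,j)$.

Conjugation in $\mathcal B$ takes transpositions to transpositions. We can therefore form the quotient $\overline{\mathcal B}$ by the subgroups they generate. Its group at $1_U$ is $\mathsf F(G)/\mathsf S(G)$, and disjoint union is well defined on it. Summing $c$ over pieces gives a functor $c\colon\overline{\mathcal B}\to\Pi$, again by (2).

An automorphism of $X_m$ that fixes the first coordinate is a product of transpositions. So all identifications $X_m\sqcup X_n\cong X_{m+n}$ over $X$ agree in $\overline{\mathcal B}$. Define
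$$\Psi(t,m)=[\theta_t\sqcup\mathrm{id}_{X_m}].$$
Both paths around a square map to $[\theta_s\sqcup\theta_t\sqcup\mathrm{id}]$. The definition is compatible with refinement, because $\theta_t$ is the disjoint union of the maps of its children. Thus $\Psi\colon\Pi\to\overline{\mathcal B}$ is a functor taking sums to disjoint unions.

The composite $c\Psi$ fixes every edge. The composite $\Psi c$ fixes the class of every $\theta_t|_V$, and these classes generate $\overline{\mathcal B}$ under the groupoid operations and disjoint union. So $c$ and $\Psi$ are mutually inverse. ∎

**Lemma 8.** *For the groupoid $H$ of a treeing $(\theta_i)$, the group $H_1(H)$ is the kernel of the boundary map*
$$\bigoplus_i C(\operatorname{dom}\theta_i,\mathbb Z)\to C_c(X,\mathbb Z),\qquad 1_V\mapsto1_{\theta_iV}-1_V .$$
*In particular, $H_1(H)$ is torsion-free.*

*Proof.* Let $E\subseteq H$ be the open set of edges, so that the direct sum is $C_c(E,\mathbb Z)$. Replace each arrow of $H$ by the signed sum of the edges on its path in the forest. This defines a *flux* map $C_c(H,\mathbb Z)\to C_c(E,\mathbb Z)$.

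Flux is the identity on $C_c(E,\mathbb Z)$. It vanishes on the image of the differential $\delta_2$, because signed paths add under composition. Modulo that image, $1_{BB'}=1_B+1_{B'}$ for bisections with matching source and range. So each function is congruent to its flux. Hence $C_c(H,\mathbb Z)/\operatorname{im}\delta_2\cong C_c(E,\mathbb Z)$, and $\delta_1$ becomes the stated map, up to sign. ∎

For $\widetilde G$, this boundary map is the direct limit of the maps $\partial$ of the nets $N^k$. By Proposition 3, its kernel is $\ker\partial$ for $N$. Restriction to the full clopen set $U$ preserves homology [M12, Theorem 3.6].

The index of a bisection $B$ is the class of $1_B$, that is, its flux. This equals the firing vector of $c(B)$, since the two agree on generators and are additive under unions and composition. Together with (4) and Proposition 7, this proves Theorem 4. ∎

## 6. Proof of Theorem A

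Choose a connected countable flag simplicial complex $Y$ of dimension at most $2$ with $\pi_1(Y)\cong Q$. The barycentric subdivision of a triangulated presentation complex will do. If $Q$ is finitely presented, take $Y$ finite.

Let $Y^0$ be the vertex set. Let $\Lambda\subseteq\{0,1\}^{Y^0}$ be the compact space of sets of pairwise nonadjacent vertices, and put $\Lambda_v=\{\omega\in\Lambda:v\in\omega\}$. These clopen sets are nonempty, and $\Lambda_v\cap\Lambda_w=\emptyset$ exactly when $v$ and $w$ are adjacent.

On the monoid $C(\Lambda,\mathbb N)\oplus\mathbb N^{(Y^0\sqcup\{z,\bar z\})}$, define a net $N_Y$ with transitions
$$t_v\colon\ 1_{\Lambda_v}+z\longrightarrow v+\bar z\qquad(v\in Y^0).$$
For the weight, use a fully supported probability measure $\lambda$ on $\Lambda$, with $\mu(v)=\lambda(\Lambda_v)$ and $\mu(z)=\mu(\bar z)=1$. For a nonempty simplex $\sigma$ put
$$m_\sigma=\Big(1_\Lambda-\sum_{v\in\sigma}1_{\Lambda_v}\Big)+\sum_{v\in\sigma}v+(3-|\sigma|)\,z+(|\sigma|-1)\,\bar z .$$

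At $m_\sigma$, the transition $t_v$ can fire forwards exactly when $v\notin\sigma$ and $\sigma\cup\{v\}$ is a simplex. It can fire backwards exactly when $v\in\sigma$ and $|\sigma|\ge2$. The result is $m_{\sigma\cup\{v\}}$ or $m_{\sigma\setminus\{v\}}$, respectively. The squares correspond to pairs consisting of a triangle and one of its vertices.

So the markings $m_\sigma$ span a component $\Sigma_Y$ of $\Sigma(N_Y)$, and this component is the standard cubical subdivision of $Y$. Fix one such marking $u_0$, and rescale so that $\mu(u_0)=1$. Then
$$\pi(N_Y,u_0)\cong Q.$$

If $Y$ is finite, $N_Y$ is a finite Petri net. Otherwise we convert it into a Petri net. Choose successively finer finite clopen partitions $\mathcal P_n$ that generate the topology of $\Lambda$. Introduce places $(n,C)$ of weight $\mu(1_C)$ for $C\in\mathcal P_n$, and *splitting* transitions
$$(n,C)\longrightarrow\sum_{C'\in\mathcal P_{n+1},\ C'\subseteq C}(n+1,C').$$
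These form a marked graph without directed cycles. On it $\partial$ is injective, as one sees by looking at the least $n$ in the support of a vector.

The evaluation map $(n,C)\mapsto1_C$ is surjective on markings. Two markings have the same image exactly when they are connected by splitting transitions, since both can be split to a common level. By Lemma 2, evaluation is unitary. Lift $u_0$ and each $1_{\Lambda_v}$ to the new places. By Lemma 1, the resulting Petri net still has group $Q$ at $u_0$.

In either case, add $r$ distinct transitions $3z\to3z$. None of them can fire in the component of $u_0$, where the coefficient of $z$ is at most $2$. So the group remains $Q$.

A vector in $\ker\partial$ has no $t_v$-coordinate, because only $t_v$ involves the place $v$. It then has no splitting coordinates either. Hence $\ker\partial\cong\mathbb Z^{(r)}$ is spanned by the added transitions, and every loop at $u_0$ has firing vector zero.

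All coefficients of all transitions are at most $3$. Theorem 4 now gives Theorem A. ∎

## 7. Proof of Theorem B

**Proposition 9.** *Let $N=(P,T)$ be a finite Petri net and let $u$ be a marking of full support. Suppose that $T=B_1\sqcup\dots\sqcup B_q$, with*
$$\sum_{t\in B_i}t^-=\sum_{t\in B_i}t^+=u\quad\text{for each }i.$$
*Then there is a free minimal action of $\mathbb F_{q+1}$ on the Cantor set, with an invariant probability measure, whose groupoid $H$ satisfies the following.*

1. *$H_0(H)\otimes\mathbb Z/2=0$, the group $H_1(H)$ is torsion-free, and $\pi(N,u)$ is a retract of $\mathsf F(H)/\mathsf A(H)$.*
2. *If the index map of $H$ is surjective, then every element of $\ker\partial$ is the firing vector of a loop at $u$.*

*Proof.* In Section 4, give the column of $p$ height exactly $u(p)$. Choose the lifts so that, for each $i$, the inputs of $B_i$ partition $P^0$, and so do the outputs. Then $U=X$, and $b_i=\bigsqcup_{t\in B_i}\theta_t$ is a homeomorphism of $X$.

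*The last generator.* The successive stackings identify $X$ with the path space of a Bratteli diagram, and $R$ with tail equivalence. Any two vertices on consecutive levels are joined by at least two edges.

Choose paths $\xi,\zeta$ in different $G$-orbits, which is possible because orbits are countable. Telescope the diagram so that they use different edges at every level. At each vertex, order the incoming edges so that the maximal edge starts on $\xi$ and the minimal edge starts on $\zeta$. At vertices of $\xi$, take the maximal edge to be the edge of $\xi$. At vertices of $\zeta$, take the minimal edge to be the edge of $\zeta$. The multiplicities make these choices compatible.

Now $\xi$ is the unique maximal path and $\zeta$ is the unique minimal path. The Vershik map $a$ is therefore a minimal homeomorphism with $a\xi=\zeta$ [HPS]. Away from $\xi$ it is locally given by bisections of $R$. Its edges, apart from $\xi\to\zeta$, form a spanning line or half-line in each $R$-orbit. Bisections of $R$ are locally powers of $a$. In particular, $a$ preserves $\mu$.

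*Freeness.* The Schreier graph of $a,b_1,\dots,b_q$ is obtained from the forest of Lemma 5 in two steps. First, the vertical spanning tree of each $R$-orbit is replaced by another spanning tree of that orbit. Then one edge is added between two different components. The result is a forest, so the action of $\mathbb F_{q+1}$ is free.

Its groupoid $H$ contains $G$ as an open subgroupoid. Halving gives $H_0(H)\otimes\mathbb Z/2=0$ and $\mathsf S(H)=\mathsf A(H)$. Lemma 8 shows that $H_1(H)$ is torsion-free.

*The retraction.* Call an arrow of $\Pi$ *vertical* if it is represented by a path of vertical firings. By Lemma 2, there is at most one vertical arrow between two markings. There is one exactly when the two markings have the same column sums after some stacking.

For each clopen $V$ there is a vertical arrow $1_V\to1_{aV}$. If $\xi\notin V$, then $a|_V$ is a compact open bisection of $R$, and $c$ provides the arrow. If $\xi\in V$, apply this to the complement of $V$ and subtract column sums.

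Define $c'(a|_V)$ to be this vertical arrow. It is additive in $V$ by uniqueness. Put $c'(b_i|_V)=c(b_i|_V)$, and extend $c'$ to $H$ by Lemma 6.

On bisections of $R$, both $c$ and $c'$ are vertical, so they agree. Hence they agree on all bisections of $G$. The composite
$$\mathsf F(G)/\mathsf S(G)\longrightarrow\mathsf F(H)/\mathsf S(H)\xrightarrow{\ c'\ }\Pi(1_X,1_X)\cong\pi(N,u)$$
is therefore the isomorphism of Proposition 7. This proves (1).

*The index.* For $g\in\mathsf F(H)$, the flux of $g$ along the $b_i$-edges is the nonvertical part of the firing vector of $c'(g)$. By (4), it comes from the firing vector of a loop at $u$ in $N$.

On the other hand, every $x\in\ker\partial$ defines a class in $H_1(G)$. Its image in $H_1(H)$ has flux $x(t)$ along the edges of $\theta_t$, for each $t\in T$. If this class is an index, then $x$ is the firing vector of a loop at $u$. This proves (2). ∎

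**Proof of Theorem B(1).** Take the finite net $N_Y$ and its marking $u_0$ from Section 6. Put
$$g^\pm=\sum_v t_v^\pm,\qquad d=u_0+g^-+g^+ .$$
The marking $d$ has full support. Add a place $w$ of weight $\mu(d)$ and two transitions
$$\alpha\colon u_0+w\to u_0+d,\qquad \beta\colon 2d-g^-\to d-g^++w .$$
In the resulting net $N$, the inputs and the outputs both add up to $u=u_0+2d+w$. Firing $\alpha$ twice connects $u_0+3w$ to $u$.

Consider the subcomplex $\Sigma_Y+3w$ of $\Sigma(N)$. At each of its vertices, the old places carry total weight $\mu(u_0)$. Each of $\alpha^+$, $\beta^-$ and $\beta^+$ has strictly larger weight on the old places. So the only new edge meeting this subcomplex is the $\alpha$-edge leaving $u_0+3w$. That edge has context $2w$, in which nothing can fire, so it lies in no square.

The component of $u$ is therefore a wedge of $\Sigma_Y$ and another complex. Hence $Q$ is a retract of $\pi(N,u)$. Apply Proposition 9 with $q=1$. ∎

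**Proof of Theorem B(2).** Take six places $p_j,\bar p_j$, for $j=1,2,3$, of equal weight, and let $u$ be their sum. Let $A_1,\dots,A_4$ be the sets that contain one place from each pair and an even number of barred places. Then $\sum_i A_i=2u$. Let $B_i$ consist of the two transitions
$$s_i\colon A_i\to u-A_i,\qquad s_i'\colon u-A_i\to A_i .$$

The markings connected to $u$ are $u$, the $2A_i$ and the $2(u-A_i)$. The only edges at $2A_i$ or $2(u-A_i)$ are one $s_i$-edge and one $s_i'$-edge, which form a directed 2-cycle through $u$. So the firing vector $x$ of any loop at $u$ satisfies $x(s_i)=x(s_i')$ for all $i$.

The vector $s_1+s_2+s_3+s_4$ lies in $\ker\partial$ and violates this condition. Apply Proposition 9 with $q=4$. ∎
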